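\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\rL}{\mathrm L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bK}{\mathbf K}
\newcommand{\bE}{\mathbb E}
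\newcommand{\ovt}{\,\overline{\otimes}\,}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[II$_1$ factors determined by their ultrapowers]{Property (T) II$_1$ factors that are determined by their ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an icc hyperbolic group with property (T), or a finite product of such groups. We prove that every II$_1$ factor with property (T) which is elementarily equivalent to $\rL(\Gamma)$ is isomorphic to $\rL(\Gamma)$, and that $\rL(\Gamma)$ is the prime model of its theory. It follows that only finitely many property (T) groups have a factor elementarily equivalent to $\rL(\Gamma)$. These results come from a structure theorem: every irreducible property (T) subfactor of an ultrapower of $\rL(\Gamma)$ can be unitarily conjugated into $\rL(\Gamma)$. The proof uses a completely positive deformation of the ultrapower, which exists although $\rL(\Gamma)$ itself is rigid.
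\end{abstract}

\maketitle

\section{Introduction}

Two II$_1$ factors $M$ and $N$ are \emph{elementarily equivalent}, written $M\equiv N$, if they satisfy the same sentences of continuous logic, or equivalently if they have isomorphic ultrapowers \cite{FHS}. This relation is far coarser than isomorphism. Indeed, each II$_1$ factor is elementarily equivalent to a continuum of pairwise non-isomorphic separable ones \cite{FHS}.

Much of the work on the subject has gone into showing that there are many elementary classes. Boutonnet, Chifan and Ioana found a continuum of them using central sequences \cite{BCI}. Chifan, Ioana and Kunnawalkam Elayavalli gave the first explicit pair of inequivalent factors without property Gamma \cite{CIK}. Peterson then brought deformation/rigidity theory to bear on ultrapowers \cite{Pe26}. He showed that no property (T) factor is elementarily equivalent to a free group factor, and he obtained a continuum of classes of full factors from free products. Matrix ultraproducts are now also known to fall into a continuum of classes \cite{AG,AT}.

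These results separate particular families of factors. They leave open a more basic question: how much of a factor without property Gamma can be recovered from its ultrapower? We show that for hyperbolic groups with property (T) the whole factor can be recovered.

\begin{main}\label{A}
Let $\Gamma$ be a finite product of icc hyperbolic groups with property (T). Put $M=\rL(\Gamma)$ and let $N$ be a II$_1$ factor with $N\equiv M$.
\begin{enumerate}
\item If $N$ has property (T), then $N\cong M$. More precisely, for all ultrafilters $\cU,\mathcal V$, every isomorphism $N^{\mathcal V}\to M^{\cU}$ carries $N$ onto a unitary conjugate of $M$.
\item In general, $N$ contains an elementary copy of $M$, and this copy is unique up to unitary conjugacy.
\end{enumerate}
\end{main}

Thus every isomorphism invariant of these factors is an invariant of their theories. For example, let $\Gamma_n$ be a torsion-free cocompact lattice in $\mathrm{Sp}(n,1)$, for $n\geq2$. The factors $\rL(\Gamma_n)$ are pairwise non-isomorphic \cite{CH}, so they are pairwise not elementarily equivalent. They are Connes-embeddable and have property (T). To our knowledge, no non-amenable factor was previously known to be determined by its theory among property (T) factors. The model for Theorem \ref{A} is Sela's theorem that elementarily equivalent torsion-free hyperbolic groups with property (T) are isomorphic \cite{Se}.

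We deduce Theorem \ref{A} from the following result, in which $\Gamma$ need not have property (T). A subfactor or an embedding is \emph{irreducible} if its relative commutant is trivial.

\begin{main}\label{B}
Let $\Gamma$ be a finite product of icc hyperbolic groups, $M=\rL(\Gamma)$, and $\cU$ an ultrafilter on any set. If $Q\subset M^{\cU}$ is an irreducible II$_1$ subfactor with property (T), then $uQu^*\subset M$ for some unitary $u\in M^\cU$.
\end{main}

This is a stability theorem: irreducible approximate embeddings of $Q$ into $M$ are close to genuine ones. Some assumption on the relative commutant is needed, because $M^\cU$ contains ultraproducts of matrix algebras. For free groups, Theorem \ref{B} follows from \cite[Theorem 1.3]{Pe26}. That proof starts from a malleable deformation of $M$, and no such deformation exists when $\Gamma$ has property (T).

\begin{mcor}\label{C}
Let $\Gamma$ be a finite product of icc hyperbolic groups and let $N\equiv\rL(\Gamma)$. A property (T) II$_1$ factor embeds irreducibly into $N$ if and only if it embeds irreducibly into $\rL(\Gamma)$.
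\end{mcor}

In particular, a property (T) factor which is elementarily equivalent to $\rL(\Gamma)$ embeds into $\rL(\Gamma)$, so it is weakly amenable by \cite{Oz08}. This excludes $\rL(\mathrm{SL}_3(\mathbb Z))$.

Our last result concerns the group itself. Popa showed that $\Lambda\mapsto\rL(\Lambda)$ is countable-to-one on icc property (T) groups \cite[Section 4]{Po07}, and this map is now known not to be injective \cite{Zh}. For hyperbolic groups the ambiguity is finite, even after passing to ultrapowers.

\begin{mcor}\label{D}
Let $\Gamma$ be as in Theorem \ref{A}. Up to isomorphism, only finitely many property (T) groups $\Lambda$ satisfy $\rL(\Lambda)\equiv\rL(\Gamma)$. In particular, only finitely many groups $\Lambda$ satisfy $\rL(\Lambda)\cong\rL(\Gamma)$.
\end{mcor}

\begin{remark}
According to the preprint \cite{Op}, a group with the same factor as the lattice $\Gamma_n$ is abstractly commensurable with $\Gamma_n$. Granting this, Theorem \ref{A} gives the same conclusion for every property (T) group $\Lambda$ with $\rL(\Lambda)\equiv\rL(\Gamma_n)$. We do not use \cite{Op} below. We do not know whether the assumption that $\Lambda$ has property (T) can be dropped. For instance, we cannot decide whether $\rL(\Gamma)\equiv\rL(\Gamma*\mathbb Z)$.
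\end{remark}

\subsection*{Comments on the proof of Theorem \ref{B}}
We follow the plan of the Bestvina--Paulin method \cite{Be,Pa}. We lift the generators of $Q$ and conjugate the lifts so that their Fourier supports are as short as possible, say of length $r_n$. If $r_n$ is bounded, we are done by compactness. If $r_n\to\infty$, we show that the lifts can be shortened, which is a contradiction.

The first step is to find a substitute for the limiting $\mathbb R$-tree. For a suitable length $\ell$, we prove in Section \ref{s:def} that the multipliers $e^{-t\ell/r_n}$ induce completely positive maps on the ultrapower. This is not a formal consequence of the tree-like geometry. An element of length $r_n$ may involve exponentially many group elements, so the bounded errors made at the centers of triangles can add up. We show that these errors have a cyclic symmetry, which allows us to absorb them. This step was suggested by the duplicity phenomenon for boundary representations of free groups \cite{HKS}. Deformations built from quasi-cocycles on hyperbolic groups go back to Chifan and Sinclair \cite{CS}.

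The second step, in Section \ref{s:short}, replaces the fixed point theorem for trees. Property (T) provides a mean on the unitaries of $Q$. Irreducibility lets us conjugate $Q$ so that almost all of its unitaries have the same length. We then cut a fixed proportion off their Fourier supports. As in \cite{Pe26}, irreducibility enters through the absence of central vectors in ultrapowers of the coarse bimodule.

\section{Preliminaries}

Embeddings of factors are unital, and icc groups are infinite. The letter $C$ denotes a constant that may change from line to line.

\subsection{Property (T)}\label{s:T}
Let $Q$ be a II$_1$ factor with property (T). It is finitely generated \cite[Section 4.4]{Po86}. By \cite[Proposition 1]{CJ}, there are $\kappa<1$ and a symmetric probability measure $\mu$ on $\mathrm U(Q)$, whose support is finite and generates $Q$, with the following property. On every $Q$-bimodule, the operator $\xi\mapsto\int y\xi y^*\,d\mu(y)$ has norm at most $\kappa$ on the orthogonal complement of the central vectors. We write $\mu_k=\mu^{*k}$.

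Consequently, an inclusion of $Q$ in a II$_1$ factor $N$ is irreducible if and only if
\begin{equation}\label{gap}
\Big\|\int yxy^*\,d\mu(y)-\tau(x)\Big\|_2\leq\kappa\|x-\tau(x)\|_2\quad\text{for all }x\in N.
\end{equation}
So irreducibility passes to ultraproducts of embeddings, and it depends only on the type of the tuple $\supp\mu$ in $N$. Moreover, two irreducible embeddings $Q\to N$ that are close enough on $\supp\mu$ have a non-zero intertwiner, and hence are unitarily conjugate.

We say that a bounded function $F$ on $\mathrm U(Q)$ has \emph{mean} $\Av_yF(y)$ if $\int F(zyz')\,d\mu_k(y)$ converges to this number uniformly in $z,z'\in\mathrm U(Q)$. Every coefficient $\langle y\xi y^*,\eta\rangle$ has a mean, and the error after $k$ steps is at most $\kappa^k\|\xi\|\|\eta\|$.

\begin{fact}\label{means}
Let $Q$ lie in a finite corner $p\cP p$ of a semifinite von Neumann algebra $(\cP,\tau)$. Let $\alpha,\beta:Q\to\cP$ be compositions of a fixed number of maps of two kinds: normal completely positive contractions that do not increase $\tau$, and left or right multiplications by contractions. Then $y\mapsto\tau(\alpha(y)\beta(y^*))$ has a mean, and the convergence is uniform in $\alpha,\beta$.
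\end{fact}

Indeed, if $\alpha,\beta$ are completely positive, then $x\otimes x'\mapsto\tau(\alpha(x)\beta(x'))$ is a binormal positive functional. So our function is $\langle y\xi y^*,\xi\rangle$, with $\|\xi\|^2=\tau(\alpha(p)\beta(p))$, and its mean is non-negative. The general case follows by polarization.

Suppose that a function of $z_1,\dots,z_m$ has a mean in each variable, uniformly in the others. Then its integrals against $\mu_k^{\otimes m}$ converge, uniformly under translations of the variables. The limit equals the iterated mean, taken in any order, and we again denote it by $\Av$.

\subsection{A length function on a hyperbolic group}
Let $G$ be an infinite hyperbolic group with left invariant word metric $d$, word length $|\cdot|$ and Gromov products $(k|h)_o$. The compactification $\overline G=G\cup\partial G$ has a visual metric $\rho$, with $\rho(k,h)\asymp e^{-c(k|h)_e}$ for $k\neq h$ \cite[Section 5]{Va}.

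Choose Lipschitz functions $f\geq0$ on $\overline G$ with small supports whose squares form a finite partition of unity. Let $\cI$ be the set of ordered pairs of these functions that have disjoint supports. Put
$$\omega=\sum_{(f,f')\in\cI}f^2\otimes f'^2,\qquad \omega_o(k,h)=\omega(o^{-1}k,o^{-1}h)\quad(o\in G).$$
The function $\omega$ is symmetric and $0\leq\omega\leq1$. If the supports are small enough, then $\omega_o(k,h)=1$ whenever $k\neq h$ and $o$ lies on a geodesic from $k$ to $h$. Also, $\omega_o(k,h)=0$ unless $k\neq h$ and $o$ is within a bounded distance of such a geodesic. Finally,
\begin{equation}\label{holder}
|\omega_o(k,h)-\omega_o(k,h')|\leq Ce^{-c(h|h')_o}.
\end{equation}
For $k,h\in G$ define $\ell(k,h)=\sum_o\omega_o(k,h)$, and put $\ell(g)=\ell(e,g)=\ell(g^{-1})$. Then $d\leq\ell\leq Cd$. For $L\geq1$ let $\sigma_L=L^{-1}1_{\{L\leq\ell<2L\}}$.

\begin{lemma}\label{length}
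\begin{enumerate}
\item We have $\sum_o|\omega_o(k,h)-\omega_o(k,h')|\leq Cd(h,h')$ for $k\in\overline G$ and $h,h'\in G$.
\item If $m$ lies on a geodesic from $k$ to $h$, then $\sum_o|\omega_o(k,h)-\omega_o(k,m)-\omega_o(m,h)|\leq C$.
\item If $h\in\partial G$ or $\ell(h)\geq3L$, then $\sum_o\sigma_L(o)\omega_o(e,h)=1+O(1/L)$. For fixed $g$, the function $o\mapsto\sigma_L(go)-\sigma_L(o)$ is non-zero at boundedly many points within a given distance of any ray from $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may assume that $h$ and $h'$ are adjacent. Only points $o$ near a geodesic from $k$ to $h$ contribute, and \eqref{holder} bounds their contributions by a geometric series in $d(o,h)$. The same argument gives (2), with a geometric series in $d(o,m)$. By (1) and (2), if $o$ is near a geodesic from $e$ to $h$, then $\ell(o)$ is, up to $O(1)$, the sum of $\omega_{o'}(e,h)$ over the points $o'$ preceding $o$. This gives (3).
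\end{proof}

So $\ell$ is additive along geodesics up to $O(1)$. If $m$ is a center of a geodesic triangle, then the $\ell$-length of each side is, up to $O(1)$, the sum of the $\ell$-distances from its endpoints to $m$. In particular, $\ell(gh)\leq\ell(g)+\ell(h)+C$.

The \emph{Schur norm} of a function $m$ on $G$ is the norm of the Schur multiplier $m(k^{-1}h)$.

\begin{lemma}\label{mult}
\begin{enumerate}
\item For large $R$ there are symmetric functions $m_R:G\to[0,1]$, with uniformly bounded Schur norms, such that $m_R=1$ on $\{\ell\leq R\}$ and $m_R=0$ on $\{\ell\geq1.05R\}$.
\item Let $F\in C_0([0,\infty))$ and $\eps>0$. For large $R$, the function $F(\ell/R)$ is uniformly within $\eps$ of a function which is supported in $\{\ell\leq C'R\}$ and has Schur norm at most $C'$. Here $C'$ depends only on $F$ and $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\cdot|_S$ be the word length for the generating set $\{\ell\leq S\}$, with $S$ large. Cutting a geodesic into pieces and using Lemma \ref{length}, we get
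$$(S-C)(|g|_S-1)\leq\ell(g)\leq(S+C)|g|_S.$$
If $F_1$ is smooth and compactly supported, then the Schur norm of $F_1(S|\cdot|_S/R)$ is bounded independently of $R$. This is \cite[Theorems 1.1 and 1.2]{MS}, which build on \cite{Oz08}. Both claims follow by taking $S$ large and choosing $F_1$ suitably.
\end{proof}

Let $\cT$ be the span of the tensors $f\otimes f'$, where $f,f'\in C(\overline G)$ have disjoint supports. We use the same letter for the analogous space over $\partial G$. For $u=\sum f_j\otimes f'_j$ write $u\circ x=\sum f_jxf_j'$. Let $\|u\|_h$ be the infimum of $\|\sum|f_j|^2\|^{1/2}\|\sum|f'_j|^2\|^{1/2}$ over all such representations of $u$. Then $\|u\circ x\|\leq\|u\|_h\|x\|$.

\begin{lemma}\label{synth}
Let $f$ be continuous and real, $U$ an open set containing $\supp f$, and $\eps>0$. Then $f\otimes1-1\otimes f=\alpha+\alpha'$, where $\alpha\in\cT$, the support of $\alpha'$ lies in $U\times U$, and $\|\alpha'\|_h\leq\eps$.
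\end{lemma}

\begin{proof}
Put $\delta=f\otimes1-1\otimes f$. Take a partition of unity $(\chi_j)$ on $\mathbb R$ with $\supp\chi_j\subset[(j-1)\eps,(j+1)\eps]$, and write $\delta=\sum_{j,j'}\delta\cdot(\chi_j(f)\otimes\chi_{j'}(f))$. The terms with $|j-j'|\geq3$ lie in $\cT$. For each other value of $j-j'$, the sum over $j$ has norm at most $4\eps$, as one sees by writing $\delta=(f-j\eps)\otimes1-1\otimes(f-j\eps)$. Finally, let $0\leq\chi\leq1$ be supported in $U$ and equal to $1$ near $\supp f$. Then $\delta-(\chi\otimes\chi)\delta\in\cT$, so we may multiply our decomposition by $\chi\otimes\chi$.
\end{proof}

\begin{lemma}\label{band}
Let $K,\mathcal F$ be Hilbert spaces and let $x$ be a bounded operator on $\ell^2(G)\otimes K$. View a bounded function $j:G\to\mathcal F$ as the operator $\delta_k\otimes\xi\mapsto j(k)\otimes\delta_k\otimes\xi$. Let $(U_a)$ be disjoint subsets of $G$, and let $U_a^+\supset U_a$ satisfy $x1_{U_a}=1_{U_a^+}x1_{U_a}$. Assume that each point lies in at most $D$ of the sets $U_a^+$, and that each $j(U_a^+)$ has diameter at most $\eps$. Then
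$$\|(jx-(1\otimes x)j)1_{\cup_aU_a}\|\leq(1+\sqrt D)\eps\|x\|.$$
\end{lemma}

\begin{proof}
Choose $j_a\in j(U_a)$. The operator equals $\sum_a(j-j_a)x1_{U_a}-(1\otimes x)\sum_a(j-j_a)1_{U_a}$. The second term has norm at most $\eps\|x\|$. The first term sends $\xi$ to a vector of squared norm at most $D\eps^2\|x\|^2\sum_a\|1_{U_a}\xi\|^2$.
\end{proof}

\subsection{Scales in the ultrapower}\label{s:scales}
From now on $\Gamma=\Gamma_1\times\dots\times\Gamma_d$ is a product of icc hyperbolic groups, each with a length $\ell$ as above. We fix an ultrafilter $\cU$. A \emph{sequence} is a family indexed by its underlying set, and limits in $n$ are taken along $\cU$.

Let $\bM=\rL(\Gamma)\ovt\mathbb B(\ell^2)$, with its usual trace $\tau$. Fix isometries $s_1,s_2,\dots\in1\otimes\mathbb B(\ell^2)$ with orthogonal ranges. Let $\cP_0$ be the algebra of sequences in $\bM$ that are bounded for $\|\cdot\|$ and for $\|\cdot\|_1$. Modulo $\|\cdot\|_2$-null sequences it is a Hilbert algebra, and we denote its von Neumann algebra by $(\cP,\tau)$. If $p=(p_n)\in\cP_0$ is a projection, then $p\cP p=\prod_\cU p_n\bM p_n$. In particular, $\rL(\Gamma)^\cU$ is a corner of $\cP$.

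When we work with one factor $G=\Gamma_i$, we write $\bM=\rL(G)\ovt\bK$ and $x=\sum_{g\in G}u_g\otimes x_g$. We identify $x$ with the matrix $x(k,h)=x_{k^{-1}h}$ in $\bB=\mathbb B(\ell^2G)\ovt\bK$. The trace of $\bB$ is denoted by $\Tr$. Elements of $\bM$ commute with left translations by $G$. If $f,f'\in C(\overline G)$ have disjoint supports, then $f(k)f'(kg)\neq0$ for at most $C|g|$ values of $k$. Hence
\begin{equation}\label{HS}
\Tr(|fxf'|^2)\leq C\sum_g|g|\,\|x_g\|_2^2 .
\end{equation}

A \emph{scale} is a sequence $r=(r_n)$ such that either $r_n=1$ for all $n$, or $\lim r_n=\infty$. Let $\cA_i\subset\cP_0$ consist of the sequences whose Fourier supports in $\Gamma_i$ lie in balls of radius $O(r_n)$. A subset of $\cA_i$ is \emph{bounded} if the operator norms, the $\|\cdot\|_2$-norms and the implied constants are uniformly bounded. Let $\cM_i$ be the weak closure of $\cA_i$ in $\cP$, and let $E_i$ be the trace preserving conditional expectation onto $\cM_i$.

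An \emph{admissible multiplier} on $\Gamma_i$ is a sequence of functions with bounded Schur norms, supported in balls of radius $O(r_n)$. It is bounded on $L^1$, $L^2$ and $L^\infty$, so it maps $\cP_0$ into $\cA_i$. The multipliers $m_{Rr}=(m_{Rr_n})$ are admissible, and they converge strongly to $E_i$ on $L^2(\cP)$ as $R\to\infty$. So the $E_i$ commute, and $E=E_1\cdots E_d$ is the expectation onto $\cM=\bigcap_i\cM_i$.

Suppose that $r_n\to\infty$. For $F\in C([0,\infty]^d)$, the Fourier multipliers $F(\ell(g_1)/r_n,\dots,\ell(g_d)/r_n)$ preserve $L^2(\cP)$, by Lemma \ref{mult}. We denote the resulting operator by $F(H_1,\dots,H_d)$. Here $H_i$ is a positive self-adjoint operator on $L^2(\cM_i)$, and it equals $\infty$ on the orthogonal complement. We put $\varphi^i_t=e^{-tH_i}$ for $t>0$.

\section{A deformation at large scales}\label{s:def}

In this section $r_n\to\infty$. Our aim is the following result.

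\begin{theorem}\label{deform}
For all $i$ and $t>0$, the map $\varphi^i_t$ is a normal completely positive contraction of $\cP$ that does not increase $\tau$.
\end{theorem}

We fix $G=\Gamma_i$ and drop the index $i$. Let $\widetilde\cA\supset\cA$ be the unital $*$-algebra of bounded sequences $x$ in $\bM$ whose supports have radius $O(r_n)$ and for which $\|x-x_e\|_2$ is bounded. For $x,y,z\in\widetilde\cA$ put
\begin{align*}
B(x,y)&=\lim r_n^{-1}\sum_g\ell(g)\tau(x_gy_{g^{-1}}),\\
T(x,y,z)&=\tfrac12\big(B(x,yz)+B(y,zx)-B(xy,z)\big).
\end{align*}
The main point is the next inequality.

\begin{proposition}\label{pos}
We have $T(a^*,a,bb^*)\geq0$ for all $a,b\in\widetilde\cA$.
\end{proposition}

\subsection{Off-diagonal corners}
Consider the Hilbert space ultraproduct of the spaces $L^2(\bB,\Tr/r_n)$. We denote its norm by $|\cdot|$, and we use the symmetric bilinear form $(X,Y)=\langle X,Y^*\rangle=\lim\Tr(X_nY_n)/r_n$. By \eqref{HS}, it contains $faf'$ for all $a\in\widetilde\cA$ and all $f,f'\in C(\overline G)$ with disjoint supports.

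Let $\mathcal B$ be the C$^*$-algebra of bounded sequences generated by $\widetilde\cA$, $C(\overline G)$ and the left translations. Let $\cH$ be the closed $\mathcal B$-bimodule generated by the vectors $faf'$.

The algebra $c_0(G)$ acts as zero on $\cH$. To see this, let $\chi$ be finitely supported. It can be moved past functions, translations and coefficients $a_e$, and it remains finitely supported. When it meets a factor $a-a_e$, we use that $|\chi(a-a_e)|=0$, because $r_n\to\infty$.

Let $\cW$ be the bidual of the quotient of $\mathcal B$ by the ideal generated by $c_0(G)$. Then $\cH$ is a normal $\cW$-bimodule, and $\cW$ contains images of $C(\partial G)$ and $G$. The left and right actions of $C(\partial G)$ give an action $X\mapsto u\cdot X$ of $C(\partial G\times\partial G)$ on $\cH$.

Let $\cN\subset\cW$ be the commutant of $C(\partial G)$ and $G$. Let $\cS$ be the $\cN$-bimodule of formal sums of terms $nan'$, with $n,n'\in\cN$ and $a\in\widetilde\cA$. Each $x\in\cS$ defines a $G$-invariant operator in $\cW$. It also defines vectors $\pi\circ x\in\cH$ for $\pi\in\cT$, by the rule $\pi\circ(nan')=n(\pi\circ a)n'$.

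If $u\in C(\partial G\times\partial G)$ vanishes near the diagonal, we put $u\circ x=u\cdot(\pi\circ x)$, where $\pi\in\cT$ equals $1$ on $\supp u$. Define
$$\widehat x=\sqrt\omega\circ x,\qquad\cC=\overline{\{\widehat x\mid x\in\cS\}}\subset\cH .$$
Then $B(a,b)=(\widehat a,\widehat b)$ for $a,b\in\widetilde\cA$. The translates of $\{\omega>0\}$ cover the complement of the diagonal, and $x$ is $G$-invariant. Therefore
\begin{equation}\label{compare}
|u\circ x|\leq C_u|\widehat x|\quad\text{for all }x\in\cS.
\end{equation}
Below, limits as $L\to\infty$ are taken along a fixed free ultrafilter on $\mathbb N$.

\begin{lemma}\label{pinch}
There is a unital completely positive $\cN$-bimodule map $\bE:\cW\to\cW$ which sends $G$-invariant elements into $\cN$. Moreover, there are $\alpha_L\in\cT$ such that $\alpha_L\circ x\to x-\bE(x)$ weak$^*$ for all $x\in\cW$.
\end{lemma}

\begin{proof}
Normalize the functions $\sigma_L(o)\omega_o(e,\cdot)$ on $\partial G$ so that their sum over $o$ is $1$, and let $h_o$ be their square roots. Let $\bE_L(x)=\sum_oh_oxh_o$, and let $\bE$ be the pointwise weak$^*$ limit of the $\bE_L$.

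The diameters of the supports of the $h_o$ tend to $0$, so $\|[f,\bE_L(x)]\|\to0$ for $f\in C(\partial G)$. For $g\in G$, Lemma \ref{length} gives $\sum_o|g\cdot h_o-h_{go}|^2\to0$ uniformly. So $\bE$ sends invariant elements into $\cN$. Finally, $1-\sum_oh_o\otimes h_o=\sum_o(h_o\otimes1)(h_o\otimes1-1\otimes h_o)$ is a $\|\cdot\|_h$-limit of elements of $\cT$, by Lemma \ref{synth}.
\end{proof}

\subsection{Tripods}
A \emph{tripod} is a finite formal sum $w$ of tensors $f_1\otimes f_2\otimes f_3$, where the $f_j\in C(\partial G)$ have pairwise disjoint supports. For such a tensor, choose functions $g_j$ with pairwise disjoint supports such that $g_j=1$ near $\supp f_j$. For $x,y,z\in\cS$ put
$$\Theta_w(x,y,z)=\big(f_1xg_2,\ (f_2yf_3)z\big),$$
and extend linearly in $w$. This is the normalized trace of $(f_1xg_2)(f_2yg_3)(f_3zg_1)$, where two of the factors are read as vectors and the third as an operator.

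The choice of the third factor does not matter. This is clear when the coefficients from $\cN$ are replaced by elements of $\mathcal B$, and the general case follows by separate weak$^*$ continuity. So $\Theta_w$ is unchanged when $w$ is translated by $G$, and
\begin{equation}\label{rot}
\Theta_w(x,y,z)=\Theta_{w^+}(y,z,x),\quad\text{where }(f_1\otimes f_2\otimes f_3)^+=f_2\otimes f_3\otimes f_1 .
\end{equation}

The next lemma is proved by moving the origin far out along one leg of the tripod.

\begin{lemma}\label{transfer}
For every tripod $w$ there is an $\cN$-bimodule map $\lambda_w:\cW\to\cW$, which vanishes on $\cN$ and sends $G$-invariant elements into $\cN$, such that
$$\Theta_w(x,y,z)=(\widehat x\,\lambda_w(y),\widehat z)\quad\text{for all }x,y,z\in\cS .$$
\end{lemma}

\begin{proof}
Let $w=f_1\otimes f_2\otimes f_3$, and extend the $f_j$ to $\overline G$ with disjoint supports. Put
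$$\lambda_L(y)=\sum_{o\in G}\sigma_L(o)f_1(o^{-1})\,(o\cdot f_2)\,y\,(o\cdot f_3),\qquad(o\cdot f)(\xi)=f(o^{-1}\xi).$$
If $f_1(o^{-1})f_j(o^{-1}\xi)\neq0$ with $j\in\{2,3\}$, then $o$ is within a bounded distance of a ray from $e$ to $\xi$. Hence $\sum_o\sigma_L(o)|f_1(o^{-1})||o\cdot f_j|^2\leq C$, so the maps $\lambda_L$ are uniformly bounded. Let $\lambda_w$ be their pointwise weak$^*$ limit. It is an $\cN$-bimodule map, and it vanishes on $\cN$ because $f_2f_3=0$.

In each term, $o\cdot f_2$ and $o\cdot f_3$ are supported in a common set whose diameter tends to $0$. So $\lambda_w(y)$ commutes with $C(\partial G)$. If $y$ is invariant, then conjugating $\lambda_L(y)$ by $g\in G$ replaces the coefficient $\sigma_L(o)f_1(o^{-1})$ by $\sigma_L(g^{-1}o)f_1(o^{-1}g)$. By Lemma \ref{length}(3) and the uniform continuity of $f_1$, this changes $\lambda_L(y)$ by $o(1)$ in norm. Thus $\lambda_w(y)\in\cN$.

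For $(f,f')\in\cI$, choose $\tilde f,\tilde f'$ with disjoint supports which equal $1$ near $\supp f$ and $\supp f'$, respectively. As $\lambda_w(y)\in\cN$, we have
$$(\widehat x\,\lambda_w(y),\widehat z)=\lim_L\sum_{(f,f')\in\cI}\big((f^2xf'^2)\lambda_L(y),\ \tilde f'z\tilde f\big).$$
For large $L$, the term indexed by $(f,f')$ and $o$ is $\sigma_L(o)f_1(o^{-1})$ times the value of $\Theta$ at the tripod $f^2\otimes f'^2(o\cdot f_2)\otimes(o\cdot f_3)$. Translate this tripod by $q=o^{-1}$ and sum the terms. The result is
$$\big(u_L\cdot(g_1xg_2),\ (f_2yf_3)z\big),\quad\text{where }u_L(\xi,\eta)=\sum_q\sigma_L(q)f_1(q)\omega_q(\xi,\eta).$$

Only points $\eta\in\supp f_2$ matter here. If the term indexed by $q$ is non-zero, then $q$ is near a geodesic from $\xi$ to $\eta$, and $(q|\eta)_e$ is bounded. So $q$ is near a ray from $e$ to $\xi$, and $\rho(q,\xi)\to0$ as $L\to\infty$. In particular, $\xi$ is close to $\supp f_1$, which justifies the insertion of $g_1$. For such $\xi$, \eqref{holder} and Lemma \ref{length}(3) give $u_L(\xi,\eta)\to f_1(\xi)$ uniformly. So the limit is $\Theta_w(x,y,z)$.
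\end{proof}

\begin{lemma}\label{symmetry}
For every tripod $w$ and all $x,y\in\cS$, we have $\widehat x\,\lambda_w(y)=\lambda_w(x)\,\widehat y$.
\end{lemma}

\begin{proof}
Put $\alpha=\lambda_w$ and $\beta=\lambda_{w^{++}}$. By \eqref{rot} and Lemma \ref{transfer},
$$(\widehat x\alpha(y),\widehat z)=(\widehat z\beta(x),\widehat y)=(\beta(x)\widehat y,\widehat z).$$
Since $\cC$ is self-adjoint, we get $\widehat x\alpha(y)=\beta(x)\widehat y$.

The left and right actions of $\cN$ on $\cC$ have the same kernel. We work in the quotient of $\cN$ by this kernel, and we have to show that $\alpha=\beta$ there.

Let $v$ be any tripod. If $\widehat{y}=0$, then $\lambda_v(y)=0$ in the quotient, because $(\widehat x\lambda_v(y),\widehat z)=(\widehat y\lambda_{v^+}(z),\widehat x)$. Applying this to the element $x\alpha(y)-\beta(x)y$ of $\cS$ gives
$$\lambda_v(x)\alpha(y)=\beta(x)\lambda_v(y).$$
Take $\lambda_v=\alpha$ and then $\lambda_v=\beta$. We obtain $(\alpha-\beta)(x)\alpha(y)=0$ and $\beta(x)(\alpha-\beta)(y)=0$ for all $x,y\in\cS$.

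The images of $\cS$ under $\alpha$, $\beta$ and $\alpha-\beta$ are two-sided ideals. The central support of the third is orthogonal to those of the first two, and it is also dominated by their supremum. So it is $0$.
\end{proof}

For $x,y\in\widetilde\cA$ define $D(x,y)=\widehat{xy}-\bE(x)\widehat y-\widehat x\,\bE(y)\in\cC$. This vector measures the failure of the Leibniz rule.

\begin{lemma}\label{defect}
Given finitely many pairs $(x,y)$ in $\widetilde\cA$ and $\eps>0$, there is a tripod $w$ such that $|D(x,y)-\widehat x\lambda_w(y)|\leq\eps$ for each of these pairs.
\end{lemma}

\begin{proof}
Let $f\otimes f'$ be one of the summands of $\omega$. Choose $\chi$ equal to $1$ near $\supp f$ and to $0$ near $\supp f'$. Since $\bE(x),\bE(y)\in\cN$, we have
\begin{multline*}
f(xy)f'-\bE(x)(fyf')-(fxf')\bE(y)\\=f(x-\bE(x))\,(\chi yf')+(fx(1-\chi))\,(y-\bE(y))f'.
\end{multline*}
The sum of the left-hand sides is $\sqrt\omega\cdot D(x,y)$.

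On the right, replace $x-\bE(x)$ by $\alpha_L\circ x$ and $y-\bE(y)$ by $\alpha_L\circ y$. We get a vector $Y_w(x,y)=\sum f_1xf_2yf_3$, where $w=\sum f_1\otimes f_2\otimes f_3$ is a tripod that does not depend on $(x,y)$. In each of its terms, $\supp f_1\times\supp f_3\subset\supp\omega$.

These vectors converge weakly to $\sqrt\omega\cdot D(x,y)$. Taking convex combinations, we may approximate in norm for all the given pairs at once. Fix a symmetric $\pi\in\cT$ equal to $1$ near $\supp\omega$. For $z\in\cS$,
$$(\sqrt\omega\cdot D(x,y),\pi\circ z)=(D(x,y),\widehat z),\qquad(Y_w(x,y),\pi\circ z)=\Theta_w(x,y,z).$$
The claim now follows from \eqref{compare} and Lemma \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pos}]
Put $z=bb^*$ and let $\eps>0$. The constants implied below depend only on $a$ and $b$. Apply Lemma \ref{defect} to the pairs $(a,z)$, $(z,a^*)$, $(a^*,a)$ and $(b,b^*)$. This set of pairs is stable under $(x,y)\mapsto(y^*,x^*)$, and $D(y^*,x^*)=D(x,y)^*$. Define
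$$\lambda(y)=\tfrac14\big(\lambda_w(y)+\lambda_w(y^*)^*\big),\qquad\bE_0=\bE+\lambda .$$
Then $\bE_0$ is a unital, $*$-preserving $\cN$-bimodule map. By Lemma \ref{symmetry}, $\widehat x\lambda(y)=\lambda(x)\widehat y$ on $\cS$. For our four pairs we get $|D(x,y)-2\widehat x\lambda(y)|\leq\eps$, that is,
\begin{equation}\label{leib}
|\widehat{xy}-\bE_0(x)\widehat y-\widehat x\,\bE_0(y)|\leq\eps .
\end{equation}
Substitute \eqref{leib} into the three terms of $T(a^*,a,z)$. Four of the six resulting terms cancel, and we are left with
$$T(a^*,a,z)=\langle\widehat a\,\bE_0(z),\widehat a\rangle+O(\eps).$$

Let $n=\bE_0(b)\in\cN$ and $y=(b-n)(b-n)^*=z-nb^*-bn^*+nn^*\in\cS$. Then $\bE_0(y)=\bE_0(z)-nn^*$. Hence
$$\langle\widehat a\,\bE_0(z),\widehat a\rangle=|\widehat an|^2+\langle\widehat a\,\bE(y),\widehat a\rangle+\langle\widehat a\lambda(y),\widehat a\rangle .$$
The first two terms are non-negative. The third equals $(\lambda(a)\widehat y,\widehat{a^*})=(\widehat y,\widehat{a^*}\lambda(a))$. Now $|\widehat y|\leq\eps$ by \eqref{leib} for the pair $(b,b^*)$, and $|\widehat{a^*}\lambda(a)|\leq|D(a^*,a)|+\eps$. So the third term is $O(\eps)$. Let $\eps\to0$.
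\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
We use the tangent bimodule construction of Dirichlet form theory, see \cite{CiS}. On the universal $2$-forms over $\widetilde\cA$, define a functional by $I(dx\,dy\,z)=T(x,y,z)$. By the Leibniz rule, $I(dx\,u\,dx'\,z)=\Psi(x,u,x',z)$, where
\begin{equation}\label{Psi}
2\Psi(x,u,x',z)=B(xu,x'z)+B(ux',zx)-B(u,x'zx)-B(z,xux').
\end{equation}
This expression is unchanged when $(x,u)$ and $(x',z)$ are exchanged. So $I(\alpha\beta)=I(\beta\alpha)$ for all $1$-forms $\alpha,\beta$.

Put $(dx)^*=d(x^*)$ and $\langle\alpha,\beta\rangle=I(\beta^*\alpha)$. Since $\bK\cong\mathbb M_m(\bK)$, Proposition \ref{pos} applies to matrices over $\widetilde\cA$. It shows that this form is positive semidefinite. The left and right multiplications are $*$-preserving, and they are exchanged by the isometry $\alpha\mapsto\alpha^*$.

They are also contractive. Indeed, let $c\in\widetilde\cA$ be self-adjoint. In each term of $\|\alpha c^m\|^2$, one argument of $B$ does not depend on $m$. Moreover, $\|c^m-(c^m)_e\|_2\leq m\|c\|^{m-1}\|c-c_e\|_2$. So $\|\alpha c^m\|^2=O(m\|c\|^{2m})$, and iterating the Cauchy--Schwarz inequality gives $\|\alpha c\|\leq\|c\|\|\alpha\|$.

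Now let $a\in\cA$ be self-adjoint, and let $f$ be a real polynomial with $f(0)=0$. Then $df(a)$ is the divided difference of $f$, evaluated at left and right multiplication by $a$, applied to $da$. As $\|da\|^2=\langle Ha,a\rangle$, we obtain
$$\langle Hf(a),f(a)\rangle\leq\sup_{|s|\leq\|a\|}|f'(s)|^2\,\langle Ha,a\rangle .$$

The algebra $\cA$ is dense in $L^2(\cM_i)$ and consists of analytic vectors for $H$, so it is a core. By lower semicontinuity, the form of $H$ does not increase under $a\mapsto\min(\max(a,0),1)$. The same holds over matrices. Thus $H$ defines a completely Dirichlet form, and $e^{-tH}$ is a symmetric completely Markov semigroup on $\cM_i$ \cite{AH,DL}. Composing with $E_i$ finishes the proof.
\end{proof}

\section{Shortening a property (T) subfactor}\label{s:short}

Throughout this section, $p\in\cP$ is a projection of trace $1$ and $Q\subset p\cP p$ is an irreducible subfactor with property (T). We use the notation of Section \ref{s:T}. Irreducibility gives
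\begin{equation}\label{erg}
\Av_y\,yay^*=\tau(a)p\quad\text{for }a\in p\cP p .
\end{equation}
An \emph{isometry} is an element $V\in\cP$ with $V^*V=p$. Replacing $Q$ by $VQV^*$ preserves all of our assumptions.

\subsection{Three lemmas}
The first lemma is the form in which we use irreducibility. We work with one factor $G=\Gamma_i$.

\begin{lemma}\label{coarse}
Fix finitely many pairs $X,X'$ of sequences in the unit ball of $L^2(\bB,\Tr)$, admissible multipliers $m,m'$ of Schur norm at most $C$, and $c_1,\dots,c_4\in\mathrm U(Q)$. For every $\eps>0$ there is a projection $q\leq p$ with $\tau(p-q)\leq\eps$ such that, for each pair and each $k$,
$$\Big|\int\lim\Tr\big(X\,m(c_1qyqc_2)\,X'\,m'(c_3qy^*qc_4)\big)\,d\mu_k(y)\Big|\leq C^2\kappa^k .$$
Here all elements are represented by suitable fixed lifts.
\end{lemma}

\begin{proof}
A Schur multiplier of norm $C$ has the form $x\mapsto A^*(x\otimes1)A'$, where $A,A':\ell^2G\to\ell^2G\otimes\ell^2$ and $\|A\|\|A'\|\leq C$. So the trace equals $\langle y(qYq)y^*,qY'q\rangle$. Here $Y,Y'$ are vectors in $L^2(\mathbb B(\ell^2G\otimes\ell^2)\ovt\bK)$, compressed by $p$, which do not depend on $y$ or $q$, and $\|Y\|\|Y'\|\leq C^2$.

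As an $\bM$-bimodule, this space is a multiple of $L^2(\bM)\otimes_\bK L^2(\bM)$. We realize it as the closed span of the words $a\,\mathbf s_jb$, with $a,b\in\bM$, in
$$\widetilde\bM=(\rL(G)*\rL(\mathbb F_\infty))\ovt\bK,$$
where $(\mathbf s_j)$ is a free semicircular family. A vector whose left and right densities with respect to $\tau$ are bounded by $K$ becomes an operator of norm at most $2\sqrt K$ \cite{Sh}. The densities of our vectors are bounded in $L^1$. So we can choose $q$ such that the vectors $qYq$ and $qY'q$ become bounded elements of $\prod_\cU p_n\widetilde\bM p_n$. These elements have trace $0$.

By \cite{Po95}, the diagonal embedding of $\rL(G)$ into its ultrapower extends to $\rL(G)*\rL(\mathbb F_\infty)$. So any element of $p_n\widetilde\bM p_n$ can be approximated, in joint moments with the lifts of $\supp\mu$, by elements of $p_n\bM p_n$ of no larger norm. Hence \eqref{gap} holds in $\prod_\cU p_n\widetilde\bM p_n$, and the estimate follows.
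\end{proof}

Let $\varphi,\varphi_1,\dots,\varphi_4$ be taken among $\id$, the $E_i$ and, if $r_n\to\infty$, the $\varphi^i_t$. By Theorem \ref{deform} and Fact \ref{means}, we may define $c(\varphi)=\Av_y\langle\varphi(y),y\rangle$ and
$$\Phi(\varphi_1,\varphi_2,\varphi_3,\varphi_4)=\Av_z\,\tau\big(\varphi_1(z_1^*z_2)\varphi_2(z_2^*z_3)\varphi_3(z_3^*z_4)\varphi_4(z_4^*z_1)\big).$$
We also use $c(\varphi)$ for products of such maps. The description of $\langle\varphi(y),y\rangle$ after Fact \ref{means} gives
\begin{equation}\label{start}
\int\langle\varphi(y),y\rangle\,d\mu(y)\leq\kappa+(1-\kappa)c(\varphi).
\end{equation}
Replacing $(z_2,z_3)$ by $(yz_2,yz_3)$ and using \eqref{erg}, we get $\Phi(\id,\varphi_2,\id,\varphi_4)=c(\varphi_2)c(\varphi_4)$.

\begin{lemma}\label{rankone}
Assume that $c(\varphi)>0$ and $\Phi(\varphi,\varphi,\varphi,\id)=\Phi(\id,\varphi^2,\id,\varphi)$. Then there is a non-zero $v\in\cP p$, in the von Neumann algebra generated by $Q$ and $\varphi(Q)$, such that
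$$\Av_y\|\varphi(y)-vyv^*\|_2^2=0.$$
\end{lemma}

\begin{proof}
Define a contraction $S$ of $L^2(\cP)p$ by the weak limit $Sb=\Av_y\varphi(y)by^*$. It is positive by the discussion after Fact \ref{means}. For $b\in\cP p$ we have $\langle Sb,b\rangle=\Av_y\langle\varphi(y),byb^*\rangle$, and $\Av_y\|byb^*\|_2^2=\|b\|_2^4$ by \eqref{erg}. Hence $\|S\|\leq\gamma$, where $\gamma^2=c(\varphi^2)=\Av_y\|\varphi(y)\|_2^2$.

On the other hand,
$$\langle S^3p,p\rangle=\Phi(\varphi,\varphi,\varphi,\id)=c(\varphi^2)c(\varphi)=\gamma^2\langle Sp,p\rangle.$$
So the spectral measure of $p$ is supported in $\{0,\gamma\}$. The element $w=Sp$ is therefore a non-zero contraction with $Sw=\gamma w$. For $v=\gamma^{1/2}w/\|w\|_2$, the mean in the statement equals $\gamma^2-2\gamma^2+\gamma^2=0$.
\end{proof}

The next lemma replaces an arbitrary $v$ by an isometry.

\begin{lemma}\label{normalize}
Let $v\in\cP p$ satisfy $\|v\|_2=1$, and let $\eps>0$. There are an isometry $V$ and an element $W=\sum_jc_js_jvz_j$ such that $\|VyV^*-WyW^*\|_2\leq\eps$ for all $y\in\mathrm U(Q)$. Here the sum is finite, $z_j\in\mathrm U(Q)$ and $\sum_jc_j^2=1$. If $vQv^*\subset\cM_i$ for some $i$, then $VQV^*\subset\cM_i$.
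\end{lemma}

\begin{proof}
Let $(z_j)$ and $(c_j^2)$ enumerate the atoms of $\mu_k$ and their masses. Then $\|W\|\leq\|v\|$, and $h=W^*W$ tends to $p$ in $\|\cdot\|_2$ as $k\to\infty$. Write $W=V_0h^{1/2}$, and let $e=V_0^*V_0$.

The von Neumann algebra $Q_1$ generated by $Q$ and $h$ is a factor. For large $k$ it contains a partial isometry $u$ with $u^*u=p-e$ and $uu^*\leq e$. Put $V=V_0+sV_0u$, where $s\in1\otimes\mathbb B(\ell^2)$ is one of the isometries $s_j$ not used in $W$. Then $V^*V=p$ and $\|V-W\|_2\to0$.

If $vQv^*\subset\cM_i$, then $WQ_1W^*\subset\cM_i$. Since $V_0=(WW^*)^{-1/2}W$, it follows that $V_0Q_1V_0^*\subset\cM_i$, and so $VQV^*\subset\cM_i$.
\end{proof}

Note that the matrix entries of $WyW^*$ are multiples of the elements $vz_jyz_{j'}^*v^*$. So for every Fourier multiplier $F$ considered here, $\langle F(WyW^*),WyW^*\rangle$ and $\langle F(vyv^*),vyv^*\rangle$ have the same mean.

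\subsection{Reduction to one scale}
In this subsection $r$ is an arbitrary scale.

\begin{proposition}\label{onescale}
If $c(E)>0$, then $VQV^*\subset\cM$ for some isometry $V$.
\end{proposition}

\begin{proof}
We argue by induction. Assume that $Q\subset\cM_j$ for all $j<i$, and that $c(E)>0$. We will find an isometry after which both conditions hold with $i+1$ in place of $i$. Put $G=\Gamma_i$.

We start with a version of the bi-exactness argument of \cite{Oz04}. For $b\in L^2(\bM)$ with $b_e=0$, let $J(b)\in L^2(\bB)$ have entries $(\omega(k,h)/\ell(k,h))^{1/2}b(k,h)$. Then $J$ is isometric and commutes with adjoints. We claim that if $a\in\bM$ is supported in $\{|g|\leq R\}$ and $b$ is supported in $\{|g|\geq KR\}$, with $K\geq4$, then
\begin{equation}\label{J}
\|J(ab)-aJ(b)\|_2\leq CK^{-1/2}\|a\|\|b\|_2 .
\end{equation}

For $k\neq e$, let $j(k)\in\ell^2(G)$ be the unit vector $o\mapsto(\omega_o(k,e)/\ell(k))^{1/2}$. By translation invariance, the left side of \eqref{J} is the norm of $ja-(1\otimes a)j$ applied to the column $(b(k,e))_k$. Lemma \ref{length}(1) gives $\|j(k)-j(k')\|^2\leq Cd(k,k')/|k|$.

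Partition $\{|k|\geq KR\}$ according to the vertex at distance $(\lfloor|k|/R\rfloor-2)R$ from $e$ on a chosen geodesic from $e$ to $k$. The cells have diameter at most $6R$. By hyperbolicity, their $R$-neighborhoods have bounded multiplicity. So \eqref{J} follows from Lemma \ref{band}.

Now fix $z_1,\dots,z_4\in\mathrm U(Q)$. Put $b=(1-E_i)(z_1^*z_2)$, $b'=(1-E_i)(z_3^*z_4)$ and
$$F(y)=\tau\big(b\,E_i(z_2^*yz_3)\,b'\,E_i(z_4^*y^*z_1)\big).$$
We claim that $|\int F\,d\mu_k|\leq C\kappa^k$. Fix $k$, and choose $R$ so large that replacing $E_i$ by $m=m_{Rr}$ changes $F$ by at most $\eps$ on $\supp\mu_k$. Since $b,b'\perp\cM_i$, they can be represented in $L^2$ by sequences supported outside the balls of radius $Kr_n$, for any given $K$. So \eqref{J} and its adjoint show that $\tau(bab'a')$ is arbitrarily close to $\lim\Tr(J(b)aJ(b')a')$, uniformly for $a,a'$ in a bounded subset of $\cA_i$. The Schur norm of $m$ does not depend on $R$, and $F$ changes little when $y$ is replaced by $qyq$. So the claim follows from Lemma \ref{coarse}.

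The difference $\Phi(\id,E_i,\id,E_i)-\Phi(E_i,E_i,E_i,E_i)$ is the mean of $F(1)$ over $z$. Replacing $(z_3,z_4)$ by $(yz_3,yz_4)$ and averaging over $y$, we see that it is $0$. Clearly $\Phi(E_i,E_i,E_i,E_i)=\Phi(E_i,E_i,E_i,\id)$, and $c(E_i)\geq c(E)>0$. So Lemma \ref{rankone} gives $v$ with $\Av_y\|E_i(y)-vyv^*\|_2^2=0$.

For $j\leq i$ we have $E_i(Q)\subset\cM_j$. For $x\in\mathrm U(Q)$, \eqref{erg} gives
$$\|v\|_2^2\,vxv^*=\Av_y(vxyv^*)(vy^*v^*),$$
and therefore $vxv^*\in\cM_j$. Also, $\Av_y\|E(vyv^*)\|_2^2=c(E)>0$. Lemma \ref{normalize} now provides the required isometry.
\end{proof}

\subsection{Concentration of lengths}
In the rest of this section, $r_n\to\infty$ and $Q\subset\cM$.

\begin{proposition}\label{pure}
For all $i$ and $t>0$, there is a non-zero $v\in\cM p$ such that $\Av_y\|\varphi^i_t(y)-vyv^*\|_2^2=0$.
\end{proposition}

\begin{proof}
Drop the index $i$. Call a subset of $\cM$ \emph{tame} if it is bounded for $\|\cdot\|$ and $\|\cdot\|_2$, and if $\|x-m_{Rr}(x)\|_2$ decays exponentially in $R$, uniformly on the set. Products of tame sets are tame. The set $\varphi_s(\mathrm U(Q))$ is tame, uniformly for $s$ in a compact subset of $(0,\infty)$.

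The forms $B(x,y)=\tau(H(x)y)$ and $\Psi$ of \eqref{Psi} extend to tame sets. In each term of \eqref{Psi}, we may apply $H$ to either argument of $B$. So $\Psi$ is $\|\cdot\|_2$-Lipschitz in each variable when the other three range over tame sets.

\smallskip
\emph{Claim. Let $x,x'$ belong to a tame set, let $s,s'>0$, and let $c_1,\dots,c_4\in\mathrm U(Q)$. Then}
$$\lim_k\int\Psi\big(x,\varphi_s(c_1yc_2),x',\varphi_{s'}(c_3y^*c_4)\big)\,d\mu_k(y)=0.$$

We make four successive approximations, each uniform in $y$. We replace $x$ and $x'$ by elements of $\cA$, and then $\varphi_s$ and $\varphi_{s'}$ by admissible multipliers, using Lemma \ref{mult}.

Let $u,z$ range over a bounded subset of $\cA$. Expanding \eqref{Psi} in matrix entries gives
$$2\Psi(x,u,x',z)=\sum\lim r_n^{-1}\Tr\big([f,x]\,u\,[f',x']\,z\big),$$
where $f\otimes f'$ runs over the summands of $\omega$. Each trace is read as a sum over closed paths of length four in $G$, and only finitely many paths contribute.

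Choose $g,g'$ with disjoint supports which equal $1$ on neighborhoods $U$ of $\supp f$ and $U'$ of $\supp f'$. By Lemma \ref{synth}, we may write $[f,x]=\alpha\circ x+\alpha'\circ x$ and $[f',x']=\beta\circ x'+\beta'\circ x'$. Here $\alpha,\beta\in\cT$, while $\alpha'$ and $\beta'$ are supported in $U\times U$ and $U'\times U'$ and have norm at most $\eps$.

The trace then differs from $\Tr((\alpha\circ x)u(\beta\circ x')z)$ by three terms, and each of them is $O(\eps r_n)$. For the term $\Tr((\alpha'\circ x)u[f',x']z)$, this holds because
$$g\,u[f',x']z\,g=(guf')(g'x'zg)-(gux'f')(g'zg)$$
has trace norm $O(r_n)$, by \eqref{HS}. The term containing $[f,x]$ and $\beta'$ is symmetric to this one. The term containing $\alpha'$ and $\beta'$ is handled by applying \eqref{HS} to $gug'$ and $g'zg$.

The sequences $r_n^{-1/2}\alpha\circ x$ and $r_n^{-1/2}\beta\circ x'$ are bounded in $L^2(\bB)$. Also, $\Psi$ changes little when $y$ is replaced by $qyq$. So the claim follows from Lemma \ref{coarse}.

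\smallskip
For $0\leq s\leq t$, put $\phi(s)=\Phi(\varphi_{t-s},\varphi_{t+s},\varphi_{t-s},\varphi_s)$, with $\varphi_0=\id$. This function is continuous, because $Q\subset\cM$ and the averages converge uniformly in $s$.

Let $a_1,\dots,a_4$ be the four factors inside the trace. For $0<s<t$, the derivative of $\tau(a_1a_2a_3a_4)$ with respect to $s$ is
\begin{multline*}
B(a_1,a_2a_3a_4)+B(a_3,a_4a_1a_2)-B(a_2,a_3a_4a_1)-B(a_4,a_1a_2a_3)\\
=2\Psi(a_1,a_2,a_3,a_4)-2\Psi(a_2,a_3,a_4,a_1).
\end{multline*}
On tame sets, $B(x,y)$ is the uniform limit of $\eps^{-1}\tau((x-\varphi_\eps(x))y)$ as $\eps\to0$. So Fact \ref{means} shows that both terms on the right have means in $z$.

The first mean is $0$. To see this, replace $(z_3,z_4)$ by $(yz_3,yz_4)$, which leaves $a_1$ and $a_3$ unchanged, and apply the claim. The second mean is $0$ by the same argument with $(z_2,z_3)$. By dominated convergence, $\phi$ is constant.

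Thus $\Phi(\varphi_t,\varphi_t,\varphi_t,\id)=\Phi(\id,\varphi_{2t},\id,\varphi_t)$. By \eqref{start}, $c(\varphi_s)\to1$ as $s\to0$. Since $s\mapsto c(\varphi_s)$ is the Laplace transform of a positive measure, $c(\varphi_t)>0$. Now apply Lemma \ref{rankone}.
\end{proof}

For non-zero $v\in\cM p$, we define the \emph{length distribution} $\nu_v$ as the probability measure on $[0,\infty]^d$ given by
$$\int F\,d\nu_v=\|v\|_2^{-4}\Av_y\langle F(H_1,\dots,H_d)(vyv^*),vyv^*\rangle .$$
The mean exists by Fact \ref{means} and the Stone--Weierstrass theorem. By \eqref{start}, $\nu_p$ is concentrated on $[0,\infty)^d$.

Let $\mathfrak N$ be the weak closure of the set of all $\nu_v$. By Lemma \ref{normalize}, the measures $\nu_V$ of isometries $V\in\cM$ are dense in $\mathfrak N$.

\begin{lemma}\label{dirac}
If $\nu\in\mathfrak N$ gives positive mass to $[0,\infty)^d$, then $\delta_s\in\mathfrak N$ for some point $s\in\supp\nu$ at which $s_1+\dots+s_d$ is minimal.
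\end{lemma}

\begin{proof}
Apply Proposition \ref{pure} to $VQV^*$. It shows that $\mathfrak N$ contains the normalization of $e^{-2tx_i}\,d\nu_V(x)$. By continuity, the same holds for $\nu$ in place of $\nu_V$.

Multiply $\nu$ by $e^{-t(x_1+\dots+x_d)}$, normalize, and let $t\to\infty$. Any limit is an element of $\mathfrak N$ supported on the compact set where $x_1+\dots+x_d$ is minimal on $\supp\nu$. Repeating this with $e^{-tx_1},\dots,e^{-tx_d}$ in turn gives a Dirac mass.
\end{proof}

\subsection{Cutting}

\begin{lemma}\label{cut}
Let $s\in[0,\infty)^d$ satisfy $\delta_s\in\mathfrak N$ and $s_i>0$, and let $\eta>0$. Then some $\nu\in\mathfrak N$ gives positive mass to the set
$$\{x\mid x_i\leq0.95s_i,\text{ and }x_j\leq s_j+\eta\text{ for }j\neq i\}.$$
\end{lemma}

\begin{proof}
Put $G=\Gamma_i$, $l=s_ir_n$ and $L=0.15\,l$. Consider the admissible multiplier $m=m_{1.02l}-m_{0.9l}$. It is supported in $A=\{0.9l\leq\ell\leq1.08l\}$ and equals $1$ on $\{0.95l\leq\ell\leq1.02l\}$.

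For $\iota=(o,f,f')\in G\times\cI$ and $k\in G$, put
$$j_\iota(k)=\sigma_L(o)^{1/2}f(o^{-1}k)f'(o^{-1}).$$
By Lemma \ref{length}(3), the vectors $j(k)=(j_\iota(k))_\iota$ satisfy $\|j(k)\|\to1$ uniformly on $A$. For $a\in\bM$ supported in $A$, we define the row
$$R(a)=\sum_\iota\Big(\sum_gj_\iota(g^{-1})\,u_{go}\otimes a_g\Big)s_\iota^*,$$
where the $s_\iota$ are distinct members of our family of isometries. Thus $R$ removes from each $g$ a final segment of length between $L$ and $2L$, and records that segment in the column index.

The map $R$ is asymptotically isometric on $L^2$, and it commutes with Fourier multipliers on the other factors $\Gamma_j$. By Lemma \ref{length}, $R(a)$ is supported in $\{\ell\leq0.93l+C\}$. We need two more properties. Below, $a,a',a''$ range over a bounded subset of $\cA_i$ and are supported in $A$.

\smallskip
(a) \emph{We have $\lim\langle a''R(a'),R(a)\rangle=\langle a''a',a\rangle$.}

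Identify $a$ with the column $(a(k,e))_k$. The left side is then $\langle(1\otimes x)ja',ja\rangle$, where $x=1_Aa''1_A$. If $x(k,k')\neq0$, then all sides of the triangle $e,k,k'$ have $\ell$-length in $[0.9l,1.08l]$. So its center is at $\ell$-distance at least $0.36l-C$ from $e$.

Let $o(k)$ be the first vertex with $\ell\geq0.33l$ on a chosen geodesic from $e$ to $k$. Then $x(k,k')\neq0$ implies that $d(o(k),o(k'))\leq C$. The vector $j(k)$ involves only points $o$ with $\ell(o)<0.3l$. Since the functions $f$ are Lipschitz, $\|j(k)-j(k')\|\to0$ uniformly over pairs with $d(o(k),o(k'))\leq C$. So (a) follows from Lemma \ref{band}, applied to the fibers of $k\mapsto o(k)$.

\smallskip
(b) \emph{For every $\eps>0$ there is $\delta>0$ such that $\lim\|zR(a)\|_2\leq\eps$ whenever $z\in\cP_0$ satisfies $\|z\|\leq1$ and $\|z\|_2\leq\delta$.}

The element $R(a)R(a)^*$ is supported in a ball of radius $O(r_n)$. So $\tau(z^*zR(a)R(a)^*)$ is unchanged if we replace $z^*z$ by a suitable truncation $m_{Cr}(z^*z)$. By the Cauchy--Schwarz inequality, it therefore suffices to treat $z$ in a bounded subset of $\cA_i$. Translation invariance gives
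$$\|zR(a)\|_2^2\leq L^{-1}\sum_{(f,f')\in\cI}\Tr(|zfaf'|^2).$$
Let $\alpha,\alpha'$ be given by Lemma \ref{synth} for $f$, and let $g$ equal $1$ on $U$ and have support disjoint from $\supp f'$. Then
$$zfaf'=f(za)f'-(\alpha\circ z)af'-(\alpha'\circ z)(gaf').$$
By \eqref{HS}, the right side has $L^2$-norm at most $\sqrt{r_n}\,(C_\alpha\|z\|_2+C\|\alpha'\|_h)$. This proves (b).

\smallskip
After conjugating $Q$ by an isometry, we may assume that $\nu_p$ is as close to $\delta_s$ as we wish. The constants in (b) do not depend on this isometry. Then $\|y-m(y)\|_2$ is small on average, for $y$ distributed according to $\mu_k$ with $k$ large. Fix $y_0\in\mathrm U(Q)$ for which it is small, and put $\zeta=R(m(y_0))$. By (a),
$$\langle m(yy_0^*)\zeta,R(m(y))\rangle=\langle m(yy_0^*)m(y_0),m(y)\rangle .$$
The right side is close to $1$ on average. By (b), we may replace $m(yy_0^*)$ by $yy_0^*$ on the left. Hence $\|yy_0^*\zeta-R(m(y))\|_2$ is small on average.

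By (b) again, $y_0^*\zeta$ is a $\|\cdot\|_2$-limit of bounded elements of $p\cP$. So there is $v\in p\cP$ such that $\|yv-R(m(y))\|_2\leq\frac14$ on average.

Let $0\leq F\leq1$ be a continuous function supported in the set in the statement, and equal to $1$ where $x_i\leq0.94s_i$ and $x_j\leq s_j+\eta/2$ for $j\neq i$. On average, $F(H_1,\dots,H_d)$ almost fixes $R(m(y))$. Therefore
$$\Av_y\|F(H_1,\dots,H_d)(yv)\|_2^2>0.$$
This quantity does not change if we replace $v$ by $E(v)$, so we may assume that $v\in p\cM$. Put $W=s_1p+s_2v^*$, where $s_1,s_2$ now denote the first two isometries of Section \ref{s:scales}. Then $yv$ is a matrix entry of $WyW^*$, so $\nu=\nu_W$ works.
\end{proof}

\begin{proposition}\label{shorten}
For every $\eps>0$ there is an isometry $V$ such that, for each $x\in\supp\mu$, the element $VxV^*$ is within $\eps$ in $\|\cdot\|_2$ of a sequence supported in $\{\max_i\ell(g_i)\leq\eps r_n\}$.
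\end{proposition}

\begin{proof}
The set of $s\in[0,\infty)^d$ with $\delta_s\in\mathfrak N$ is closed, and it is non-empty by Lemma \ref{dirac}. Choose a point in it with the least sum of coordinates. If this point were non-zero, then Lemma \ref{cut} with small $\eta$, followed by Lemma \ref{dirac}, would give a point with a smaller sum. So $\delta_0\in\mathfrak N$.

Let $\eps'>0$, and let $m$ be the product of the multipliers $m_{\eps'r}$ on the $d$ factors. Choose $V$ with $\nu_V$ close to $\delta_0$. For $x\in\supp\mu$ we can then find $y\in\mathrm U(Q)$ such that $m$ moves both $VxyV^*$ and $VyV^*$ by at most $\eps'$. So $VxV^*$ is within $C\eps'$ of $m(VxyV^*)\,m(VyV^*)^*$. This element is supported in $\{\max_i\ell(g_i)\leq3\eps'r_n\}$. Take $\eps'$ small.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{B}}
Identify $M^\cU$ with $p\cP p$, where $p=1\otimes e_{11}$. Lift each $y\in\supp\mu$ to a sequence of unitaries $y_n\in M$. Let $P_{>R}$ be the projection of $L^2(\bM)$ onto the Fourier coefficients with $\max_i\ell(g_i)>R$.

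For each $n$, let $r_n\geq1$ be the least integer for which some partial isometry $V_n\in\bM$ with $V_n^*V_n=p$ satisfies
\begin{equation}\label{min}
\int\|P_{>r_n}(V_ny_nV_n^*)\|_2^2\,d\mu(y)<\frac{1-\kappa}2 .
\end{equation}
Replace $Q$ by $VQV^*$, where $V=(V_n)$. If $\lim r_n=\infty$, we use the scale $(r_n)$. Otherwise we use the constant scale $1$. In either case, \eqref{min} gives $\int\|E(y)\|_2^2\,d\mu(y)>\kappa$, so $c(E)>0$ by \eqref{start}. By Proposition \ref{onescale}, we may conjugate again and assume that $Q\subset\cM$.

Suppose that $\lim r_n=\infty$. Apply Proposition \ref{shorten} with a small $\eps$, and lift the resulting isometry. We find that, for $\cU$-almost every $n$, inequality \eqref{min} can be achieved with $r_n-1$ in place of $r_n$. This contradicts the minimality of $r_n$.

So the scale is constant. This means that every $x\in Q$ is a $\|\cdot\|_2$-limit of sequences supported in a finite subset of $\Gamma$ that does not depend on $n$. It remains to control the coefficients in $\mathbb B(\ell^2)$.

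Let $(p_n)$ now represent the unit of $Q$, with $\tau(p_n)=1$, and write $p_n=\sum_{g\in\Gamma}u_g\otimes p_{n,g}$. The operator $h_n=p_{n,e}=\sum_gp_{n,g}p_{n,g}^*$ is positive and has trace $1$. After conjugating by partial isometries in $\mathbb B(\ell^2)$, we may assume that $h_n$ is diagonal with decreasing entries.

Let $e_D$ be the projection onto the first $D$ coordinates. Then $\|(1-e_D)p_{n,g}\|\leq D^{-1/2}$ for all $g$. Given $\eps>0$, choose a finite set $F\subset\Gamma$ outside of which $p_n$ has $\|\cdot\|_2$-norm at most $\eps$, for $\cU$-almost every $n$. Since $p_n=p_n^2$, we get
$$\|(1-e_D)p_n\|_2\leq|F|D^{-1/2}+\eps .$$

It follows that each $x=(x_n)\in Q$ is, up to an arbitrarily small error, a bounded sequence in a fixed finite dimensional subspace of $L^2(\bM)$. So $\theta(x)=\lim x_n$ exists in $\|\cdot\|_2$. The projection $\theta(1)$ has trace $1$, and after one more conjugation we may assume that $\theta(1)=1\otimes e_{11}$. Then $\theta(Q)\subset M$. The product of all the partial isometries we have used is a unitary $u\in M^\cU$, and it conjugates the original algebra $Q$ onto $\theta(Q)$. \qed

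\subsection{Proof of Theorem \ref{A} and of the corollaries}
Let $M=\rL(\Gamma)$, where $\Gamma$ is a finite product of icc hyperbolic groups. Let $Q$ be a II$_1$ factor with property (T), and let $\bar y$ be the tuple $\supp\mu$. We use the standard fact that a separable factor which is elementarily equivalent to $M$ embeds elementarily into $M^\cU$, for any free ultrafilter $\cU$ on $\mathbb N$.

\begin{lemma}\label{principal}
Let $\theta:Q\to M$ be an irreducible embedding and let $N\equiv M$. Then there is an embedding $\theta':Q\to N$ such that $\theta'(\bar y)$ has the same type in $N$ as $\theta(\bar y)$ has in $M$.
\end{lemma}

\begin{proof}
Let $\mathfrak t$ be the type of $\theta(\bar y)$, and let $Z$ be the set of its realizations in $M$. We claim that if $\bar x_n$ are tuples in $M$ whose types converge to $\mathfrak t$, then $\operatorname{dist}(\bar x_n,Z)\to0$.

Indeed, for any free ultrafilter $\cU$ on $\mathbb N$, the tuple $(\bar x_n)$ realizes $\mathfrak t$ in $M^\cU$. So it defines an embedding of $Q$, which is irreducible by \eqref{gap}. By Theorem \ref{B}, we have $(\bar x_n)=(u_n\bar xu_n^*)$ for a tuple $\bar x$ in $M$ and unitaries $u_n\in M$. Then $\bar x\in Z$, and so $u_n\bar xu_n^*\in Z$. This proves the claim.

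We can therefore choose non-negative formulas $\psi_j$ vanishing on $\mathfrak t$ with two properties. First, the sets $\{\psi_j<1\}$ form a decreasing neighborhood basis of $\mathfrak t$. Second, every tuple in $M$ with $\psi_j<1$ is within $2^{-j}$ of $Z$.

Since $N\equiv M$, some tuple in $N$ satisfies $\psi_1<1$. Moreover, every tuple in $N$ with $\psi_j<1$ is within $2^{1-j}$ of a tuple with $\psi_{j+1}<1$. We obtain a Cauchy sequence in $N$ whose limit realizes $\mathfrak t$. As $\bar y$ generates $Q$, this limit defines $\theta'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $Q$ embeds irreducibly into $M$, then Lemma \ref{principal} and \eqref{gap} give an irreducible embedding into $N$. Conversely, let $Q\subset N$ be irreducible. Choose a separable elementary subfactor of $N$ that contains $Q$, and embed it elementarily into $M^\cU$. Then $Q$ is irreducible in $M^\cU$ by \eqref{gap}, so Theorem \ref{B} applies.
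\end{proof}

\begin{lemma}\label{finite}
Any sequence of irreducible embeddings $\theta_n:Q\to M$, $n\in\mathbb N$, has two unitarily conjugate terms.
\end{lemma}

\begin{proof}
The ultraproduct of the $\theta_n$ is irreducible. By Theorem \ref{B}, after conjugating each $\theta_n$, the tuples $\theta_n(\bar y)$ converge along $\cU$. Two of them are then as close as we wish, and Section \ref{s:T} shows that the corresponding embeddings are conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Now $M$ has property (T), and we take $Q=M$.

We first show that every elementary embedding $\theta:M\to M$ is surjective. Its powers are elementary, hence irreducible. By Lemma \ref{finite}, there are $k,j\geq1$ such that $\theta^k(\bar y)$ and $\theta^k(\theta^j(\bar y))$ are unitarily conjugate. As $\theta^k$ is elementary, $\bar y$ and $\theta^j(\bar y)$ are approximately unitarily conjugate. By Section \ref{s:T}, $\theta^j$ is inner. So $\theta$ is surjective.

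Next we prove (2). Lemma \ref{principal}, applied to $\id_M$, gives an elementary embedding $M\to N$. Let $\theta_1,\theta_2$ be two such embeddings. To compare them, we may assume that $N$ is separable and is an elementary subfactor of $M^\cU$. By Theorem \ref{B}, each $\theta_i$ is conjugate in $M^\cU$ to an embedding $M\to M$. This embedding is elementary, so it is an automorphism.

Hence there is an automorphism $\alpha$ of $M$ such that $\theta_1$ and $\theta_2\circ\alpha$ are conjugate in $M^\cU$. They are then approximately conjugate in $N$, and so conjugate in $N$ by Section \ref{s:T}. This proves (2).

Finally, assume that $N$ has property (T), and let $\Theta:N^{\mathcal V}\to M^\cU$ be an isomorphism. The restriction of $\Theta$ to $N$ is elementary, hence irreducible. By Theorem \ref{B}, there is a unitary $u\in M^\cU$ such that $\iota=\operatorname{Ad}(u)\circ\Theta|_N$ maps $N$ into $M$. The map $\iota:N\to M$ is elementary. Compose it with an elementary embedding $M\to N$ given by (2). The composition is surjective by the first paragraph, so $\iota(N)=M$. This proves (1).
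\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
If $\rL(\Lambda)\equiv M$, then $\rL(\Lambda)$ is a II$_1$ factor, so $\Lambda$ is icc. By \cite{CJ}, $\Lambda$ has property (T) if and only if $\rL(\Lambda)$ does. In view of Theorem \ref{A}, it is enough to consider groups $\Lambda$ with an identification $\rL(\Lambda)=M$.

Each such group gives a comultiplication $\Delta_\Lambda:M\to M\ovt M=\rL(\Gamma\times\Gamma)$. It is defined by $\Delta_\Lambda(u_g)=u_g\otimes u_g$ on the canonical unitaries of $\Lambda$, and it is irreducible because $\Lambda$ is icc. By Lemma \ref{finite}, applied to $\Gamma\times\Gamma$, it suffices to prove the following: if $\Delta_\Lambda=\operatorname{Ad}(\Omega)\circ\Delta_{\Lambda'}$ for a unitary $\Omega$, then $\Lambda\cong\Lambda'$. We use the height argument of \cite{IPV}.

Let $(v_h)$ be the canonical unitaries of $\Lambda'$. For $g\in\Lambda$ write $u_g=\sum_hc_hv_h$. We have
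$$\langle(u_g\otimes u_g)\Omega,\ \Omega\Delta_{\Lambda'}(u_g)\rangle=1.$$
Approximate $\Omega$ within $1/10$ in $\|\cdot\|_2$ by a finite combination of the $v_a\otimes v_b$, chosen independently of $g$. The left side is then within $1/2$ of a fixed finite linear combination of sums of the form $\sum_h\overline{c_h}\,c_{a'ha^{-1}}\,c_{b'hb^{-1}}$. Each such sum has modulus at most $\max_h|c_h|$. Hence
$$\inf_{g\in\Lambda}\max_{h\in\Lambda'}|\tau(u_gv_h^*)|>0.$$
By \cite[Theorem 3.1]{IPV}, this condition implies that $\Lambda\cong\Lambda'$.
\end{proof}

\end{document}
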